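\documentclass[12pt]{article}
\usepackage{a4,amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\supp}{{\rm supp}}
\newcommand{\diam}{{\rm diam}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\ddc}{dd^c}
\newcommand{\Cc}{\mathscr{C}}
\newcommand{\Ec}{\mathscr{E}}
\newcommand{\Fc}{\mathscr{F}}
\newcommand{\Gc}{\mathscr{G}}
\newcommand{\Lc}{\mathscr{L}}
\newcommand{\Sc}{\mathscr{S}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}

\title{Optimal speed of equidistribution for periodic points of meromorphic maps with dominant topological degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
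Consider a meromorphic map with dominant topological degree $d_t$ on a compact K\"ahler manifold of dimension $k$. We prove that its isolated periodic points of period $n$, as well as the repelling ones, approach the equilibrium measure at speed $(d_{k-1}/d_t+\epsilon)^{n/2}$ against Lipschitz functions, where $d_{k-1}$ is the dynamical degree of order $k-1$. For the periodic points of an endomorphism of $\P^k$ of algebraic degree $q$, we obtain the speed $(1/q+\epsilon)^n$ against $\Cc^2$ functions. Both exponents are optimal.
\end{abstract}

\noindent
{\bf Classification AMS 2020:} 37F80, 32U40, 32H50

\noindent
{\bf Keywords:} meromorphic map, periodic point, speed of equidistribution, inverse branch, renewal.

\section{Introduction}

Let $(X,\omega)$ be a connected compact K\"ahler manifold of dimension $k$ with $\int_X\omega^k=1$, and let $f:X\to X$ be a dominant meromorphic map. Its {\it dynamical degrees} are the numbers
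$$d_p:=\lim_{n\to\infty}\Big(\int_X (f^n)^*(\omega^p)\wedge\omega^{k-p}\Big)^{1/n},\qquad 0\leq p\leq k,$$
and $d_t:=d_k$ is its {\it topological degree}. Our standing hypothesis is that this degree is {\it dominant}: $d_t>d_p$ for all $p<k$. The probability measures
$$\mu_n:=d_t^{-n}(f^n)^*(\omega^k)$$
then converge to {\it the equilibrium measure} $\mu$, which satisfies $f^*(\mu)=d_t\mu$ and $f_*(\mu)=\mu$, see \cite{DS04,DS06a,Guedj}.

Let $\Gamma_n\subset X\times X$ be the closure of the graph of $f^n$ and let $\Delta$ be the diagonal. The set $P_n$ of {\it isolated periodic points} of period $n$ consists of the points $a$ such that $(a,a)$ is isolated in $\Gamma_n\cap\Delta$. The {\it multiplicity} of $a$ is that of this intersection. Let $RP_n\subset P_n$ be the set of {\it repelling} points: their orbits avoid the indeterminacy set of $f$, and the eigenvalues of $Df^n(a)$ lie outside the closed unit disc. Dinh, Nguy\^en and Truong proved in \cite{DNT} that $P_n$, $RP_n$ and their intersections with $\supp(\mu)$ are equidistributed with respect to $\mu$. Our first main result gives the speed in their theorem.

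\begin{theorem}\label{th_1}
Let $f:X\to X$ be a meromorphic map with dominant topological degree. Let $Q_n$ be any set with $RP_n\cap\supp(\mu)\subset Q_n\subset P_n$, whose points are counted with or without multiplicity. For all $\epsilon>0$ and $0<\alpha\leq 1$, there is a constant $C>0$ such that
$$\Big|\frac{1}{d_t^n}\sum_{a\in Q_n}\varphi(a)-\langle\mu,\varphi\rangle\Big|\leq C\,\|\varphi\|_{\Cc^\alpha}\Big(\frac{d_{k-1}}{d_t}+\epsilon\Big)^{\alpha n/2}$$
for every $n\geq1$ and every function $\varphi$ of class $\Cc^\alpha$ (or Lipschitz, if $\alpha=1$). In particular, $d_t^{-n}\#Q_n=1+O\big((d_{k-1}/d_t+\epsilon)^{n/2}\big)$.
\end{theorem}

The rate depends only on the degrees of $f$. In every dimension, both estimates fail for some maps if $\epsilon$ is negative, see Remark \ref{rk_optimal}.

For endomorphisms of $\P^k$ of algebraic degree $q\geq2$, we have $d_{k-1}/d_t=1/q$. Equidistribution is due in this case to Lyubich \cite{Lyubich} for $k=1$ and to Briend-Duval \cite{BD99} in general. Rates for maps defined over number fields were found by Favre and Rivera-Letelier \cite{FRL} for $k=1$, by Yap \cite{Yap} for $k=2$, and by Dinh-Yap in higher dimension, see \cite{DDK}. For arbitrary endomorphisms of $\P^k$, de Th\'elin, Dinh and Kaufmann \cite{DDK} obtained a bound $O(\xi^{\alpha n})$. Their constant $\xi<1$ depends on the H\"older exponent of the Green function, and they point out that it is not optimal. Theorem \ref{th_1} replaces it with any number larger than $q^{-1/2}$. For general meromorphic maps there is no H\"older Green function to work with, and we know of no earlier rate. For saddle periodic points, see the recent works \cite{DDK2,LZ}.

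When $k=1$, Gauthier and Vigny \cite{GV} proved the bound $O(\sqrt n\,q^{-n/2})$ for $\Cc^1$ functions, which is finer than Theorem \ref{th_1} in this case; see also Okuyama \cite{Okuyama} for related one-variable estimates. Our second main result goes beyond the rate $q^{-n/2}$ in every dimension, including $k=1$, for smoother functions. It requires no arithmetic or Diophantine condition.

\begin{theorem}\label{th_2}
Let $f$ be a holomorphic endomorphism of $\P^k$ of algebraic degree $q\geq2$. For all $\epsilon>0$ and $0<\alpha\leq2$, there is a constant $C>0$ such that
$$\Big|\frac{1}{q^{kn}}\sum_{a\in P_n}\varphi(a)-\langle\mu,\varphi\rangle\Big|\leq C\,\|\varphi\|_{\Cc^\alpha}\Big(\frac1q+\epsilon\Big)^{\alpha n/2}$$
for every $n\geq1$ and every function $\varphi$ of class $\Cc^\alpha$. Here the points of $P_n$ are counted with multiplicity.
\end{theorem}

As in \cite{BD99,DNT,DDK}, the proof of Theorem \ref{th_1} combines an upper bound for $\#P_n$ with a construction of repelling points from contracting inverse branches. The difference is that we use a finite family of balls which does not depend on $n$, and we never estimate the mass of $\mu$ near an analytic set. We pull a ball back along a backward orbit until it meets an obstruction, and then we start again with a new ball. The orbits which still need a new ball at time $t$ have weight about $(d_{k-1}/d_t)^{t/2}$ at most. We close each orbit at its last restart. This is a smooth version of the renewal structure of Young's towers \cite{Young}. We control it with a drift function and a weighted Lipschitz estimate, as is done for Markov chains in \cite{HMS}. Theorem \ref{th_2} has an independent proof, based on Yomdin's theorem.

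The paper is arranged in the following way. Section \ref{s_orbits} contains the notation and two estimates on backward orbits. Inverse branches are constructed in Section \ref{s_branches}, and the renewal weights are studied in Section \ref{s_renewal}. Theorem \ref{th_1} is proved in Section \ref{s_periodic}. In Section \ref{s_endo} we prove Theorem \ref{th_2} and check that the exponents are optimal.

\section{Meromorphic maps and backward orbits}\label{s_orbits}

In this section we set up the random backward iteration of $f$ and prove two preparatory results. For currents, Lelong numbers and quasi-plurisubharmonic (quasi-p.s.h.) functions, see \cite{Demailly}. We write $d:=d_t$ and fix positive numbers $\theta_0,\theta,\rho$ with
$$d_{k-1}/d<\theta_0<\theta<\rho^2<1.$$
The letter $C$ denotes constants which may depend on $f$ and on the objects fixed along the way, but not on $n$ or on other running indices.

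The mass of a positive closed current $T$ is denoted by $\|T\|$. If $T$ has bidegree $(1,1)$, we define $(f^n)_*(T)$ by pulling $T$ back to a desingularization of $\Gamma_n$ with the first projection and pushing the result forward with the second one. This operation is compatible with cohomology, and
\begin{equation}\label{e_mass}
\|(f^n)_*(T)\|\leq C(\theta_0d)^n\|T\|,
\end{equation}
see \cite[Sections 2 and 3]{DNT}. The log-concavity of $p\mapsto d_p$ gives $d_p\leq d_{k-1}$ for $p<k$. We will also use that, for every proper analytic subset of $X$, some quasi-p.s.h. function has Lelong number at least $1$ at each point of this subset \cite[Lemma 2.1]{DP}.

Let $\widehat\Gamma$ be a K\"ahler desingularization of $\Gamma_1$, with projections $\tau_1,\tau_2:\widehat\Gamma\to X$. Fix a proper analytic set $\Sigma\subset X$ such that $\tau_2$ is an unramified covering over $X\setminus\Sigma$ and $\tau_1$ maps $\tau_2^{-1}(X\setminus\Sigma)$ biholomorphically onto a Zariski open set $U$. Then $f:U\to X\setminus\Sigma$ is a holomorphic unramified covering of degree $d$.

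A {\it backward orbit of length $n$} is a sequence $x=(x_0,\ldots,x_n)$ with $x_j\in U$ and $f(x_j)=x_{j-1}$ for $1\leq j\leq n$. We write $x_{[s,t]}:=(x_s,\ldots,x_t)$. Let $X_n$ be the set of points from which exactly $d^n$ such orbits start. Since $X\setminus X_{n+1}=\Sigma\cup\tau_2(\tau_1^{-1}(X\setminus X_n))$, each $X_n$ is a dense Zariski open set. The orbits of length $n$ starting in $X_n$ form an unramified covering of $X_n$. Backward orbits starting in $X_\infty:=\cap X_n$ stay in $X_\infty$.

For $y\in X_n$, denote by $\E_y$ the average over the $d^n$ orbits of length $n$ with $x_0=y$. These averages are compatible when $n$ varies. We will often use the Markov property
$$\E_y\big[\Phi(x_{[0,s]})\Phi'(x_{[s,n]})\big]=\E_y\big[\Phi(x_{[0,s]})\,\E_{x_s}\Phi'\big].$$
Define $\Lambda\psi(y):=\E_y\psi(x_1)$, so that $\Lambda^n\psi(y)=\E_y\psi(x_n)$. The measures $\mu_n$ are absolutely continuous, hence carried by $X_\infty$, and $\langle\mu_n,\Lambda^l\psi\rangle=\langle\mu_{n+l},\psi\rangle$.

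An {\it inverse branch of order $n$} on a ball $B$ is a sequence $g=(g_0,\ldots,g_n)$ of holomorphic maps from $B$ to $X$ such that $g(y)$ is a backward orbit starting at $y$ for every $y\in B$. The maps $g_j$ are biholomorphic onto their images. An orbit $x$ {\it follows} $g$ if $x_0\in B$ and $x=g(x_0)$. By uniqueness of lifts, two branches which agree at a point are equal. For the same reason, if one member of a continuous path of orbits starting in $B$ follows $g$, then all members do. The graphs of the maps $g_n$ give disjoint open subsets of $\Gamma_n$. So for every positive closed $(1,1)$-current $T$ we have
\begin{equation}\label{e_sheets}
\sum_g g_n^*(T)\leq (f^n)_*(T)\quad\text{on } B,
\end{equation}
with equality if $B\subset X_n$.

The first proposition provides a function which pushes backward orbits away from a given analytic set.

\begin{proposition}\label{p_drift}
Let $Z$ be a proper analytic subset of $X$. There is a Borel function $W:X_\infty\to[1,\infty]$ such that $W(y)\to\infty$ as $y\to Z$, the sequence $\langle\mu_n,W^2\rangle$ is bounded, and
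\begin{equation}\label{e_drift}
\Lambda^n(W^2)\leq\theta^nW^2+2\qquad\text{for all } n\geq0.
\end{equation}
\end{proposition}

It will matter that the constant $2$ does not depend on $Z$.

\proof
Let $\mathscr P$ be the set of quasi-p.s.h. functions $u$ with $\ddc u\geq-\omega$ and $\max u=0$. Their pull-backs to a desingularization of $\Gamma_j$ form a compact family in $L^1$. Hence, for each $j$, the set $\Lambda^j\mathscr P$ is bounded in $L^1(X)$.

For $u\in\mathscr P$, we have $\ddc\Lambda^Nu=T^+-T^-$ with
$$T^+:=d^{-N}(f^N)_*(\omega+\ddc u),\qquad T^-:=d^{-N}(f^N)_*(\omega).$$
By \eqref{e_mass}, we can fix $N$ so large that the common class of these currents contains a smooth form $\gamma\leq\frac12\theta^N\omega$. Then $T^\pm=\gamma+\frac12\theta^N\ddc u^\pm$ with $u^\pm\in\mathscr P$. The functions $\Lambda^Nu+\frac12\theta^Nu^-$ and $\frac12\theta^Nu^+$ differ almost everywhere by a constant, which is bounded independently of $u$. Both are locally quasi-p.s.h. on $X_N$, so this holds everywhere on $X_N$. As $u^-\leq0$, we get
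$$\Lambda^Nu\geq\tfrac12\theta^Nu^+-C\quad\text{on } X_N.$$

Choose $u_0\in\mathscr P$ equal to $-\infty$ on $Z$. Put $u_{j+1}:=u_j^+$ and $V_0:=-\sum_{j\geq0}2^{-j}u_j$. Then $\Lambda^NV_0\leq\theta^NV_0+2C$. The function $V:=\sum_{j<N}\theta^{-j}\Lambda^jV_0$ is integrable and at least equal to $-u_0$. It satisfies $\Lambda V\leq\theta V+C$ on $X_\infty$, with a new constant $C$. By iteration, $\Lambda^nV\leq\theta^nV+C_0$ for some $C_0>0$. The function $W:=(1+V/C_0)^{1/2}$ satisfies \eqref{e_drift}, and integrating \eqref{e_drift} against $\omega^k$ bounds $\langle\mu_n,W^2\rangle$.
\endproof

Next we compare the trees of preimages of two points. By \eqref{e_mass}, the positive closed currents
$$\omega_n:=\sum_{s=0}^n(\theta d)^{-s}(f^s)_*(\omega)$$
have bounded mass. On the connected manifold $X_n$, the current $\omega_n$ is a K\"ahler form. Let $D_n$ be the associated path distance on $X_n$. Distances between preimage trees appear in \cite{HH}, and the Sobolev argument below adapts an idea of Dinh-Sibony \cite{DS06b}.

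\begin{proposition}\label{p_distance}
The norm of $D_n$ in $L^2(\mu_i\otimes\mu_j)$ is bounded independently of $n,i,j$.
\end{proposition}
\proof
Assume first that $i=j=0$. In a coordinate ball, almost every segment $[y,y']$ avoids the analytic set $X\setminus X_n$. As in the usual proof of Poincar\'e's inequality, the integral over $(y,y')$ of the squared $\omega_n$-length of this segment is at most $C\|\omega_n\|$. We conclude with the triangle inequality, using a fixed finite cover of $X$ by overlapping balls.

For the general case, it is enough to prove that
\begin{equation}\label{e_L2}
\|h\|_{L^2(\mu_j)}\leq\|h\|_{L^2(\mu_0)}+C
\end{equation}
for every function $h\geq0$ on $X_n$ which is $1$-Lipschitz for $D_n$. Indeed, we can then apply \eqref{e_L2} to each variable of $D_n$ in turn. By truncation, we may assume that $h$ is bounded.

Put $h_j:=(\Lambda^j(h^2))^{1/2}$. Locally on $X_{n+j}$, this is the quadratic mean of the functions $h\circ g_j$, where $g$ runs over the branches of order $j$. So $h_j$ is locally Lipschitz there, and
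$$\sqrt{-1}\,\partial h_j\wedge\overline\partial h_j\leq Cd^{-j}(f^j)_*(\omega_n)$$
almost everywhere. The pull-back by $\tau_1$ of the right-hand side has mass at most $C\theta^j$, by \eqref{e_mass} and because this mass is cohomological. Analytic sets are removable for the Sobolev space $W^{1,2}$. So Poincar\'e's inequality on $\widehat\Gamma$ gives a constant $c_j\geq0$ with $\|h_j\circ\tau_1-c_j\|_{L^2(\widehat\Gamma)}\leq C\theta^{j/2}$.

The probability measures $\tau_1^*(\omega^k)$ and $d^{-1}\tau_2^*(\omega^k)$ have bounded densities on $\widehat\Gamma$. The $L^2$ norms of $h_j\circ\tau_1$ for these measures are $\|h\|_{L^2(\mu_j)}$ and $\|h\|_{L^2(\mu_{j+1})}$. Both are therefore within $C\theta^{j/2}$ of $c_j$. Summing their differences over $j$ gives \eqref{e_L2}.
\endproof

\section{Construction of trees of inverse branches}\label{s_branches}

The aim of this section is to count, order by order, the inverse branches of a small ball which cannot be continued.

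Consider a ball of center $a$ and radius $r$, relatively compact in a chart. Let $B^n$ be the concentric ball of radius $r_n:=\frac r2\big(1+\frac1{n+1}\big)$, and let $B$ be the one of radius $r/2$. We define by induction a family $\Gc_n$ of inverse branches of order $n$ on $B^n$. The family $\Gc_0$ contains only the identity. A branch $g\in\Gc_n$ {\it fails} if $g_n(B^{n+1})$ meets $\Sigma$, and it {\it survives} otherwise. A surviving branch has exactly $d$ extensions to branches of order $n+1$ on $B^{n+1}$. These extensions form $\Gc_{n+1}$.

Let $\Fc_n$ and $\Sc_n$ be the sets of failing and surviving branches in $\Gc_n$. The {\it size} of $g\in\Gc_n$ is
$$\sigma(g):=\diam\, g_n(B^{n+1})\ \text{ if } g\in\Sc_n,\qquad \sigma(g):=1+\diam\, g_n(B^{n+1})\ \text{ if } g\in\Fc_n.$$

\begin{proposition}\label{p_branches}
For every $0<\kappa<1$, there is a proper analytic set $Z\subset X$ with the following property. For each $a\notin Z$, we can choose $r>0$ and $C_a>0$ so that, for all $n\geq0$,
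$$\#\Fc_n\leq\kappa(\theta d)^n\qquad\text{and}\qquad\sum_{g\in\Gc_n}\sigma(g)^2\leq C_a(\theta d)^n.$$
In particular, $\Fc_0$ is empty.
\end{proposition}

As in \cite{DNT}, the obstruction will be measured by a positive closed $(1,1)$-current $R$. For such a current $T$ in a chart, write
$$\nu(T,z,s):=s^{2-2k}\int_{B(z,s)}T\wedge\beta^{k-1}.$$
Here $\beta$ is the Euclidean K\"ahler form, normalized so that this quantity decreases to the Lelong number $\nu(T,z)$ when $s$ decreases to $0$. The following lemma is the holomorphic case of the small energy estimate for harmonic maps \cite{Schoen}. We include the short classical argument.

\begin{lemma}\label{l_energy}
There is a constant $C$, depending only on $(X,\omega)$, such that every holomorphic map $h$ from a ball $B(z,s)\subset\C^k$ to $X$ satisfies
$$\big(\diam\, h(B(z,s/4))\big)^2\leq C\,\nu(h^*\omega,z,s).$$
\end{lemma}
\proof
We may assume that $z=0$, $s=1$ and $h$ is not constant. As $X$ is compact, we may also assume that $e:=\nu(h^*\omega,0,1)$ is small. Let $w$ maximize $(\frac12-|w|)\|Dh(w)\|$ on $\{|w|\leq\frac12\}$. Put $\lambda:=\|Dh(w)\|$ and $t:=\frac12(\frac12-|w|)$. Then $\|Dh\|\leq2\lambda$ on $B(w,t)$.

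Let $t':=\min(t,c/\lambda)$ with $c>0$ a small fixed constant. The set $h(B(w,t'))$ lies in one chart of a fixed finite atlas. The mean value inequality for $Dh$ in this chart and the monotonicity of $\nu$ give
$$(\lambda t')^2\leq C\nu(h^*\omega,w,t')\leq C\nu(h^*\omega,w,1/2)\leq Ce.$$
For $e$ small, this forces $t'=t$. By the choice of $w$, we get $\|Dh\|\leq8\lambda t\leq C\sqrt e$ on $B(0,1/4)$.
\endproof

\noindent
{\bf End of the proof of Proposition \ref{p_branches}.}
Let $T$ be a positive closed $(1,1)$-current with Lelong number at least $1$ at each point of $\Sigma$. By \eqref{e_mass}, the series
$$R:=\sum_{n\geq0}4^{2k}(n+1)^{4k}(\theta d)^{-n}(f^n)_*(T)$$
converges. By Siu's theorem \cite{Siu}, $Z:=\{\nu(R,\cdot)\geq\kappa\}$ is a proper analytic set. For $a\notin Z$, choose $r$ such that $\nu(R,a,r)\leq\kappa$. Put $s_n:=r/(4(n+1)^2)$. Every ball of radius $s_n$ centered in $B^{n+1}$ lies in $B^n$.

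If $g\in\Fc_n$, then $g_n^*(T)$ has Lelong number at least $1$ at a point of $B^{n+1}$. Hence
$$\int_{B^n}g_n^*(T)\wedge\beta^{k-1}\geq s_n^{2k-2}\geq 4^{-2k}(n+1)^{-4k}r^{2k-2}.$$
Summing over $g$ and using \eqref{e_sheets}, we obtain $(\theta d)^{-n}\#\Fc_n\leq\nu(R,a,r)\leq\kappa$.

Two points of $B^{n+1}$ are joined by a chain of $O((n+1)^2)$ balls of radius $s_n/4$ centered in $B^{n+1}$. So Lemma \ref{l_energy} gives, for $g\in\Gc_n$,
$$\big(\diam\, g_n(B^{n+1})\big)^2\leq C_a(n+1)^{4k}\int_{B^n}g_n^*(\omega)\wedge\beta^{k-1}.$$
By \eqref{e_mass} and \eqref{e_sheets}, the sum of these terms is at most $C_a(n+1)^{4k}(\theta_0d)^n$. Together with the bound on $\#\Fc_n$, this gives the second estimate.
\hfill$\square$

\section{Renewal weights and decay of correlations}\label{s_renewal}

We now cut backward orbits into pieces which follow failing branches. Fix $0<\kappa<1$ such that
\begin{equation}\label{e_kappa}
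\sqrt{3\kappa}\,\sum_{l\geq1}\theta^{l/2}\rho^{-l}\leq1.
\end{equation}
Let $Z$ be given by Proposition \ref{p_branches}, and then $W$ by Proposition \ref{p_drift}. Let $B_0$ be an open neighbourhood of $Z$ on which $\theta W^2+2\leq\rho^2W^2$. By \eqref{e_drift}, we have $\Lambda W\leq\rho W$ on $B_0\cap X_\infty$.

Cover $X\setminus B_0$ by finitely many balls $B_1,\ldots,B_m$, each of which is the ball $B$ of a tree satisfying Proposition \ref{p_branches}. We denote the corresponding objects by $B_i^n$, $\Gc_{i,n}$, $\Fc_{i,n}$ and $\Sc_{i,n}$. Fix a smooth partition of unity $\chi_0,\ldots,\chi_m$ with $\supp(\chi_i)\subset B_i$. Fix also $0<\epsilon_0<1$ such that the closed $\epsilon_0$-neighbourhood of $\supp(\chi_i)$ lies in $B_i$ for each $i$. Let $L\geq1$ be a Lipschitz constant for all the $\chi_i$, and let $\Lc$ be the set of $L$-Lipschitz functions from $X$ to $[0,1]$.

For a backward orbit $x$ of length $l$, we define $F_i(x),S_i(x)\in\{0,1\}$. Both vanish if $x_0\notin B_i$. Assume that $x_0\in B_i$.
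\begin{itemize}
\item For $i\geq1$, we put $F_i(x)=1$ exactly when $x$ follows a branch in $\Fc_{i,l}$, and $S_i(x)=1$ exactly when $x$ follows a branch in $\Sc_{i,l}$.
\item For $i=0$, we put $F_0(x)=1$ exactly when $l=1$, and $S_0(x)=1$ exactly when $l=0$. Thus, near $Z$ we simply wait for one step.
\end{itemize}
By construction, an orbit of length $n$ with $x_0\in B_i$ satisfies
\begin{equation}\label{e_first}
S_i(x)+\sum_{l=1}^nF_i(x_{[0,l]})=1.
\end{equation}
In particular, $S_i(x_{[0,l]})$ is non-increasing in $l$. Put $F(x):=\sum_i\chi_i(x_0)F_i(x)$. For $x$ of length $t\geq1$, define
$$A(x):=\sum_{0=t_0<\cdots<t_p=t}\ \prod_{j=1}^pF(x_{[t_{j-1},t_j]}),\qquad
A^+(x):=\sum_{l=1}^t\sum_{i=0}^mF_i(x_{[0,l]})A(x_{[l,t]}).$$
The first sum runs over all subdivisions of $[0,t]$ by integers. For $t=0$, put $A=A^+=1$. The number $A(x)$ is the weight of a restart at time $t$, and $A\leq A^+$.

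Multiply \eqref{e_first} by $\chi_i(x_0)$, sum over $i$, and argue by induction on the length for the orbits $x_{[l,n]}$. This gives the {\it renewal identity}
\begin{equation}\label{e_renewal}
\sum_{t=0}^n\sum_{i=0}^mA(x_{[0,t]})\,\chi_i(x_t)\,S_i(x_{[t,n]})=1
\end{equation}
for every orbit $x$ of length $n$. The terms with $t=n$ show that $A\leq1$.

\begin{proposition}\label{p_decay}
Let $\varphi,\chi\in\Lc$ and $t\geq0$. For orbits $x$ of length $t$, put
$$\Psi(x):=\varphi(x_0)A(x)\chi(x_t),$$
and let $\psi(y):=\E_y\Psi$. Then for all $j\geq0$ and $0\leq l\leq n$,
$$\big\|\Lambda^l\psi-\langle\mu_n,\psi\rangle\big\|_{L^2(\mu_j)}\leq C\rho^{l+t}.$$
\end{proposition}

Taking $t=j=0$ and $\chi=1$, and letting $n\to\infty$, we recover the following estimate from \cite{DS06b}:
\begin{equation}\label{e_mu}
|\langle\mu_l-\mu,\varphi\rangle|\leq C\rho^l\qquad\text{for }\varphi\in\Lc.
\end{equation}
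The proof of the proposition rests on two lemmas.

\begin{lemma}\label{l_tail}
For $y\in X_\infty$ and $t\geq0$, we have
$$\E_yA(x_{[0,t]})\leq\rho^tW(y)\qquad\text{and}\qquad\E_yA^+(x_{[0,t]})\leq(m+1)\rho^tW(y).$$
\end{lemma}
\proof
We claim that, for every $i$,
$$\sum_{l\geq1}\rho^{-l}\,\E_y\big[F_i(x_{[0,l]})W(x_l)\big]\leq W(y).$$
For $i=0$, this follows from the choice of $B_0$. For $i\geq1$, we have $\E_yF_i(x_{[0,l]})\leq\kappa\theta^l$ by Proposition \ref{p_branches}, and $\Lambda^l(W^2)\leq3W^2$ by \eqref{e_drift}. The claim then follows from the Cauchy-Schwarz inequality and \eqref{e_kappa}.

Both estimates are clear for $t=0$. For $t\geq1$, we have $A(x)=\sum_lF(x_{[0,l]})A(x_{[l,t]})$. So the first estimate follows by induction from the Markov property, the claim and $\sum\chi_i=1$. The second one follows from the first one and the claim.
\endproof

\begin{lemma}\label{l_deform}
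Let $x$ and $x'$ be the ends of a continuous path of backward orbits of length $t$. Assume that, for each $s$, the point of index $s$ describes a set of diameter at most $e_s$. Then
$$\Psi(x)-\Psi(x')\leq C\sum_{s=0}^te_s\,A^+(x_{[s,t]}).$$
\end{lemma}

The weights on the right-hand side do not involve $x'$. This will allow us to take for $x'$ a periodic orbit, on which we have no estimate.

\proof
We first show that, for $s<s'$ and every $i$,
$$\chi_i(x_s)F_i(x_{[s,s']})-\chi_i(x'_s)F_i(x'_{[s,s']})\leq Ce_sF_i(x_{[s,s']}).$$
This is clear if the first term vanishes or if $e_s\geq\epsilon_0$. Otherwise, the point of index $s$ stays in $B_i$ along the path. Hence $F_i(x'_{[s,s']})=F_i(x_{[s,s']})=1$, and we use that $\chi_i$ is Lipschitz.

Changing one factor at a time in the products which define $A$, we get
$$A(x)-A(x')=\sum_{0\leq s<s'\leq t}A(x'_{[0,s]})\big(F(x_{[s,s']})-F(x'_{[s,s']})\big)A(x_{[s',t]}).$$
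Since $0\leq A\leq1$, this is at most $C\sum_{s<t}e_sA^+(x_{[s,t]})$. Finally, $\Psi(x)-\Psi(x')$ is equal to
$$\big(\varphi(x_0)-\varphi(x_0')\big)A(x)\chi(x_t)+\varphi(x_0')\big(A(x)-A(x')\big)\chi(x_t)+\varphi(x_0')A(x')\big(\chi(x_t)-\chi(x_t')\big).$$
The first term is at most $Le_0A^+(x)$ and the last one is at most $Le_t$.
\endproof

\noindent
{\bf End of the proof of Proposition \ref{p_decay}.}
Put $N:=l+t$. Join two points $y,y'\in X_\infty$ by a smooth path in $X_N$, of length $D$ for $\omega_N$. Its lifts define a bijection $x\mapsto x'$ between the orbits of length $N$ starting at $y$ and those starting at $y'$. Let $e_s(x)$ be the $\omega$-length of the lift joining $x_s$ to $x'_s$. It depends only on $x_{[0,s]}$. By Minkowski's inequality and the definition of $\omega_N$, we have $(\E_ye_s^2)^{1/2}\leq\theta^{s/2}D$.

Put $W_l:=\theta^{l/2}W(y)+2$. By \eqref{e_drift}, we have $\E_y[W(x_s)^2]\leq W_l^2$ for $s\geq l$. We apply Lemma \ref{l_deform} to $x_{[l,N]}$ and $x'_{[l,N]}$, and then the Markov property and Lemma \ref{l_tail}. This gives
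\begin{align*}
\Lambda^l\psi(y)-\Lambda^l\psi(y')&\leq C\sum_{s=l}^N\rho^{N-s}\,\E_y[e_sW(x_s)]\\
&\leq C\sum_{s=l}^N\rho^{N-s}\theta^{s/2}DW_l\leq C\rho^t\theta^{l/2}DW_l.
\end{align*}
We may replace $D$ with its infimum $D_N(y,y')$. On the other hand, $0\leq\psi\leq\rho^tW$ by Lemma \ref{l_tail}, so the left-hand side is also at most $\rho^tW_l$. Therefore
\begin{align*}
\Lambda^l\psi(y)-\Lambda^l\psi(y')&\leq C\rho^t\min\big(1,\theta^{l/2}D_N(y,y')\big)\big(\theta^{l/2}W(y)+2\big)\\
&\leq C\rho^{l+t}\big(W(y)+D_N(y,y')\big).
\end{align*}
The same holds with $y$ and $y'$ exchanged. By Propositions \ref{p_drift} and \ref{p_distance}, the left-hand side has norm at most $C\rho^{l+t}$ in $L^2(\mu_j\otimes\mu_{n-l})$. It remains to integrate in $y'$ and to use $\langle\mu_{n-l},\Lambda^l\psi\rangle=\langle\mu_n,\psi\rangle$.
\hfill$\square$

\section{Periodic points of meromorphic maps}\label{s_periodic}

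Theorem \ref{th_1} will follow from an upper bound and a lower bound. The upper bound is a quantitative form of \cite[Proposition 5.1]{DNT}. We use the blow-up of the diagonal; see \cite{Li} and the references there for this way of counting periodic points.

\begin{proposition}\label{p_upper}
The number of points of $P_n$, counted with multiplicity, is at most $d^n(1+C\theta^{n/2})$.
\end{proposition}
\proof
Let $\pi_1,\pi_2$ be the projections of $Y:=X\times X$ onto its factors. Put $\omega_Y:=\pi_1^*\omega+\pi_2^*\omega$ and $T_n:=[\Gamma_n]\wedge\pi_1^*\omega$. By the definition of the dynamical degrees,
$$\|[\Gamma_n]\|\leq Cd^n\qquad\text{and}\qquad\|T_n\|\leq C(\theta d)^n.$$

By K\"unneth's formula, the class $\{\Delta\}$ contains a form $\pi_2^*\omega^k+\sum\pi_1^*\gamma_l\wedge\pi_2^*\gamma'_l$ with $\deg\gamma_l\geq1$. On the regular part of $\Gamma_n$, let $\xi\leq1$ be the norm of the differential of $\pi_1|_{\Gamma_n}$. There, the last sum is bounded by $C\xi\,\omega_Y^k$, and $\xi^2\omega_Y^k\leq C\pi_1^*\omega\wedge\omega_Y^{k-1}$. The Cauchy-Schwarz inequality gives
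\begin{equation}\label{e_lefschetz}
\big|\{\Gamma_n\}\smallsmile\{\Delta\}-d^n\big|\leq C\|T_n\|^{1/2}\|[\Gamma_n]\|^{1/2}\leq C\theta^{n/2}d^n.
\end{equation}
This proves the proposition for $k=1$. Assume now that $k\geq2$.

Let $\Pi:\widehat Y\to Y$ be the blow-up along $\Delta$ and $H$ its exceptional hypersurface. Put $p:=\pi_1\circ\Pi$. Then $p|_H$ is a $\P^{k-1}$-bundle over $X$. Fix a K\"ahler form $\widehat\omega$ on $\widehat Y$ such that $\widehat\omega^{k-1}$ has integral $1$ on the fibers of this bundle. The class $\Pi^*\{\Delta\}$ vanishes on $\widehat Y\setminus H$. So it is the direct image of a class on $H$, which we can take of bidegree $(k-1,k-1)$. By the Leray-Hirsch theorem, there are real closed $(j,j)$-forms $\alpha_j$ on $X$ such that
$$\Pi^*\{\Delta\}=\{H\}\smallsmile\sum_{j=0}^{k-1}\{p^*\alpha_j\wedge\widehat\omega^{k-1-j}\}.$$
Applying $\Pi_*$ shows that $\alpha_0=1$.

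Let $\Gamma_n'$ be the strict transform of $\Gamma_n$, and let $H_n$ be the effective cycle $\Gamma'_n\cdot H$. It contains the fiber of $H$ over each $a\in P_n$, with a coefficient equal to the multiplicity of $a$ \cite[Sections 4.3 and 7.1]{Fulton}. So the number to be bounded is at most
$$\int_{H_n}\widehat\omega^{k-1}=\{\Gamma_n\}\smallsmile\{\Delta\}-\sum_{j=1}^{k-1}\int_{H_n}p^*\alpha_j\wedge\widehat\omega^{k-1-j}.$$
We have $\pm\alpha_j\leq C\omega^j$ and $p^*\omega\leq C\widehat\omega$, and the class $\{H\}$ contains a smooth form bounded by $C\widehat\omega$. Hence the modulus of the last sum is at most
$$C\int_{H_n}p^*\omega\wedge\widehat\omega^{k-2}\leq C\int_{\Gamma'_n}p^*\omega\wedge\widehat\omega^{k-1}.$$

The last integral is the mass of $\Pi^*(T_n)$ on $\widehat Y\setminus H$. By \cite[Theorem 1.1]{DS04}, $T_n$ is a limit of differences $T^+_\nu-T^-_\nu$ of smooth positive closed forms of mass at most $C\|T_n\|$. For cohomological reasons, $\|\Pi^*(T^+_\nu)\|\leq C\|T_n\|$. So this integral is at most $C\|T_n\|\leq C(\theta d)^n$, and we conclude with \eqref{e_lefschetz}.
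\endproof

Let $RP_n^*$ be the set of points of $RP_n\cap\supp(\mu)$ whose orbits lie in $U$. This set is permuted by $f$. Each $a\in RP^*_n$ has an infinite $n$-periodic backward orbit $p^a=(p^a_0,p^a_1,\ldots)$ with $p^a_0=a$. Here is the lower bound.

\begin{proposition}\label{p_lower}
For $\varphi\in\Lc$ and $n\geq1$, we have
$$d^{-n}\sum_{a\in RP_n^*}\varphi(a)\geq\langle\mu,\varphi\rangle-Cn\rho^n.$$
\end{proposition}

Fix $\varphi$ and $n$. For $0\leq t\leq n$, let $\Psi_{i,t}$ and $\psi_{i,t}$ be the functions of Proposition \ref{p_decay} with $\chi=\chi_i$. Put
$$c_{i,t}:=\langle\mu_n,\psi_{i,t}\rangle\qquad\text{and, for } i\geq1,\qquad b_{i,l}:=d^{-l}\#\Sc_{i,l}.$$
Let $J$ be the set of indices $i\geq1$ such that $B_i$ meets $\supp(\mu)$. We will write the renewal identity once for random orbits and once for periodic orbits. The next lemma compares the two expansions term by term.

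\begin{lemma}\label{l_closing}
For $i\in J$ and $0\leq t\leq n$, we have
$$d^{-n}\sum_{a\in RP^*_n}S_i(p^a_{[0,n]})\,\Psi_{i,t}(p^a_{[n-t,n]})\geq b_{i,n-t}\,c_{i,t}-C\rho^n.$$
\end{lemma}
\proof
Put $l:=n-t$ and drop the indices of $\Psi_{i,t}$, $\psi_{i,t}$ and $c_{i,t}$. Let $\E$ be the average of $\E_y$ over $y\in B_i$ with respect to $\omega^k$. Under $\E$, the law of $x_j$ is at most $C\mu_j$. For an orbit $x$ of length $n$ starting in $B_i$, put $\sigma_s(x):=\sigma(g)$ if $x_{[0,s]}$ follows a branch $g\in\Gc_{i,s}$, and $\sigma_s(x):=0$ otherwise. Define
$$\Ec(x):=\sum_{s=l}^n\sigma_s(x)A^+(x_{[s,n]}).$$
Proposition \ref{p_branches} gives $\E\sigma_s^2\leq C\theta^s$. By Lemma \ref{l_tail} and Proposition \ref{p_drift},
\begin{equation}\label{e_error}
\E\,\Ec\leq C\sum_s\rho^{n-s}\,\E[\sigma_sW(x_s)]\leq C\sum_s\rho^{n-s}\theta^{s/2}\leq C\rho^n.
\end{equation}

\smallskip\noindent
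{\bf Step 1.} We show that
\begin{equation}\label{e_step1}
b_{i,l}\,c\leq\E\big[S_i(x_{[0,l]})\Psi(x_{[l,n]})\big]+C\rho^n.
\end{equation}
By the Markov property and \eqref{e_first}, the difference between this expectation and $b_{i,l}\,c$ is
$$\E\big[S_i(x_{[0,l]})(\psi(x_l)-c)\big]=\E\big[\Lambda^l\psi(x_0)-c\big]-\sum_{j=1}^l\E\big[F_i(x_{[0,j]})\big(\Lambda^{l-j}\psi(x_j)-c\big)\big].$$
Recall that $\E F_i(x_{[0,j]})\leq\theta^j$. By the Cauchy-Schwarz inequality and Proposition \ref{p_decay}, the modulus of the right-hand side is at most $C\sum_{j=0}^l\theta^{j/2}\rho^{n-j}\leq C\rho^n$.

\smallskip\noindent
{\bf Step 2.} We pass from survival up to time $l$ to survival up to time $n$. More precisely, we show that
\begin{equation}\label{e_step2}
\big(S_i(x_{[0,l]})-S_i(x)\big)\Psi(x_{[l,n]})\leq\epsilon_0^{-1}\Ec(x).
\end{equation}
We may assume that $x_{[0,j]}$ follows a branch $g\in\Fc_{i,j}$ for some $l<j\leq n$. Consider a subdivision of $[l,n]$ which gives a non-zero term in $A(x_{[l,n]})$. Let $s$ be its last point with $s\leq j$. We claim that $\sigma_s(x)\geq\epsilon_0$.

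If $s=j$, the claim follows from the definition of the size. Otherwise, the next point $s'$ of the subdivision satisfies $s<j<s'$, so $s'-s\geq2$. Hence there is an index $i'\geq1$ such that $x_s\in\supp(\chi_{i'})$ and $x_{[s,s']}$ follows a branch $h\in\Fc_{i',s'-s}$. This branch has survived at order $j-s$, so $h_{j-s}(B_{i'})$ avoids $\Sigma$. Suppose that $\sigma_s(x)<\epsilon_0$. Then $g_s(B_i^{j+1})\subset B_{i'}$. By uniqueness of branches, $g_j=h_{j-s}\circ g_s$ on $B_i^{j+1}$. So $g_j(B_i^{j+1})$ avoids $\Sigma$, although $g$ fails. This contradiction proves the claim.

The subdivisions which contain a given point $s$ contribute $A(x_{[l,s]})A(x_{[s,n]})$ in total. By the claim,
$$\Psi(x_{[l,n]})\leq A(x_{[l,n]})\leq\sum_{l\leq s\leq n,\ \sigma_s(x)\geq\epsilon_0}A(x_{[s,n]})\leq\epsilon_0^{-1}\Ec(x).$$

\smallskip\noindent
{\bf Step 3.} We close the orbits. Call $g\in\Sc_{i,n}$ {\it closing} if $\sigma(g)<\epsilon_0$ and $g_n(B_i)$ meets $\supp(\chi_i)$. In this case $g_n(B_i)\Subset B_i$, so $g_n$ strictly contracts the Kobayashi metric of $B_i$. It has an attracting fixed point $a_g$, which is the limit of all its orbits in $B_i$. This is a repelling periodic point of $f$, and its orbit $g(a_g)$ lies in $U$. Since $f^*(\mu)=d\mu$, the map $g_n$ sends the non-empty set $B_i\cap\supp(\mu)$ into itself. Therefore $a_g\in RP_n^*$ and $S_i(p^{a_g}_{[0,n]})=1$. The point $a_g$ determines the orbit $g(a_g)$, hence the branch $g$.

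Let $x$ be an orbit starting in $B_i$ which follows some $g\in\Sc_{i,n}$. If $g$ is closing, we apply Lemma \ref{l_deform} to the image under $g$ of the segment $[x_0,a_g]$. This gives
$$\Psi(x_{[l,n]})\leq\Psi(p^{a_g}_{[l,n]})+C\Ec(x).$$
If $g$ is not closing, then $\chi_i(x_n)=0$ or $\sigma_n(x)\geq\epsilon_0$. In both cases, $\Psi(x_{[l,n]})\leq\epsilon_0^{-1}\Ec(x)$. Each branch in $\Sc_{i,n}$ is followed with probability $d^{-n}$, so
$$\E\big[S_i(x)\Psi(x_{[l,n]})\big]\leq d^{-n}\sum_{a\in RP_n^*}S_i(p^a_{[0,n]})\Psi(p^a_{[l,n]})+C\,\E\,\Ec.$$
The lemma follows from this inequality, \eqref{e_error}, \eqref{e_step1} and \eqref{e_step2}.
\endproof

\noindent
{\bf End of the proof of Proposition \ref{p_lower}.}
Multiply \eqref{e_renewal} by $\varphi(x_0)$, apply $\E_y$ and integrate with respect to $\mu_n$. We obtain
$$\langle\mu_n,\varphi\rangle=c_{0,n}+\sum_{i=1}^m\sum_{t=0}^nb_{i,n-t}\,c_{i,t}.$$
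Lemma \ref{l_tail} gives $c_{0,n}\leq\rho^n\langle\mu_n,W\rangle\leq C\rho^n$. If $i\geq1$ is not in $J$, then $\langle\mu,\chi_i\rangle=0$, and \eqref{e_mu} gives $c_{i,t}\leq\langle\mu_{n+t},\chi_i\rangle\leq C\rho^n$. Using \eqref{e_mu} again, we get
\begin{equation}\label{e_random}
\langle\mu,\varphi\rangle\leq\sum_{i\in J}\sum_{t=0}^nb_{i,n-t}\,c_{i,t}+Cn\rho^n.
\end{equation}

Now apply \eqref{e_renewal} to $p^a_{[0,n]}$ with $a\in RP_n^*$. Since $S_i(p^a_{[t,n]})\geq S_i(p^a_{[t,t+n]})$, we have
$$\varphi(a)\geq\sum_{i\in J}\sum_{t=0}^n\Psi_{i,t}(p^a_{[0,t]})\,S_i(p^a_{[t,t+n]}).$$
For fixed $t$, the map $a\mapsto a':=p^a_t$ is a permutation of $RP_n^*$. Moreover, $p^a_{[t,t+n]}=p^{a'}_{[0,n]}$ and $p^a_{[0,t]}=p^{a'}_{[n-t,n]}$. So, after summing over $a$, the term of index $(i,t)$ becomes the sum in Lemma \ref{l_closing}. That lemma and \eqref{e_random} give the result.
\hfill$\square$

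\medskip\noindent
{\bf End of the proof of Theorem \ref{th_1}.}
Put $\nu_n:=d^{-n}\sum_{a\in Q_n}\delta_a$, where $\delta_a$ is the Dirac mass at $a$. By Proposition \ref{p_upper}, its mass is at most $1+C\rho^n$. Since $Q_n\supset RP_n^*$, Proposition \ref{p_lower} applied to $\varphi$ and to $1-\varphi$ gives
$$|\langle\nu_n-\mu,\varphi\rangle|\leq Cn\rho^n\qquad\text{for }\varphi\in\Lc.$$
The number $\rho^2$ can be chosen arbitrarily close to $d_{k-1}/d$. So the theorem holds for Lipschitz functions.

Let now $\|\varphi\|_{\Cc^\alpha}\leq1$ with $\alpha<1$. For $0<s\leq1$, the function $\varphi$ is within $Cs^\alpha$, in the uniform norm, of a function of Lipschitz norm at most $Cs^{\alpha-1}$. The choice $s=\rho^n$ gives $|\langle\nu_n-\mu,\varphi\rangle|\leq Cn\rho^{\alpha n}$, and the theorem follows.
\hfill$\square$

\begin{remark}\rm
Let $\theta^{1/2}<\lambda<1$. By Cauchy's formula, a closing branch satisfies $\|Dg_n(a_g)\|\leq C\sigma(g)$. By Proposition \ref{p_branches}, this bound exceeds $\lambda^n$ for at most $C(\theta d/\lambda^2)^n$ branches. We can discard them in Step 3. Hence the points of $RP_n^*$ whose multipliers all have modulus at least $\lambda^{-n}$ satisfy the estimate of Theorem \ref{th_1}, with the additional error $Cn(\theta/\lambda^2)^n\|\varphi\|_\infty$.
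\end{remark}

\section{Periodic points of endomorphisms of $\P^k$}\label{s_endo}

In this section we prove Theorem \ref{th_2}. So $f$ is an endomorphism of $\P^k$ of algebraic degree $q\geq2$, and $\omega=\ddc\log\|z\|$ is the Fubini-Study form of mass $1$. Let $\widetilde f$ be a homogeneous lift of $f$ to $\C^{k+1}$. Fix $n\geq1$ and define
$$u:=\log\frac{\|z\wedge\widetilde f^n(z)\|}{\|z\|\,\|\widetilde f^n(z)\|}\leq0,\qquad \Theta_M:=\omega+(f^n)^*\omega+\ddc\max(u,-M)$$
for $0\leq M\leq\infty$. The function $e^u$ is comparable to $\dist(z,f^n(z))$. The currents $\Theta_M$ are positive and closed, of mass $q^n+1$. Their potentials are locally bounded outside the finite set $P_n$, so their wedge products are defined. By Demailly's comparison theorem \cite[Chapter III]{Demailly}, the mass of $\Theta_\infty^k$ at a point of $P_n$ is the multiplicity of this point. The main step is to show that $u$ can be truncated at a level which is linear in $n$.

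\begin{proposition}\label{p_truncate}
For every $\epsilon'>0$, there are constants $C$ and $C_1\geq1$ such that, for all $n\geq1$ and $M:=C_1n$,
$$|\langle\Theta_\infty^k-\Theta_M^k,\varphi\rangle|\leq Ce^{5\epsilon'n}q^{(k-1)n}\|\varphi\|_{\Cc^2}.$$
\end{proposition}

Put $\Omega:=\sum_{j=0}^n(f^j)^*\omega$, and consider the Bowen balls
$$\mathbb B_n(z,r):=\{w:\ \dist(f^j(z),f^j(w))<r\ \text{ for } 0\leq j\leq n\}.$$
We use the Yomdin-Gromov reparametrization theorem for $\Cc^\infty$ maps in the following form, see \cite{Yomdin,Gromov87,Buzzi}. {\it Given $\epsilon'>0$, there are $\eta>0$ and $C>0$ such that, for all $z$ and $n$, the ball $\mathbb B_n(z,20\eta)$ is covered by the images of at most $Ce^{\epsilon'n}$ maps $\phi:[0,1]^{2k}\to\P^k$ of class $\Cc^1$ with $\|D(f^j\circ\phi)\|\leq1$ for $0\leq j\leq n$.}

We fix such an $\eta$, as small as we need. The constants below may depend on it. Each $\phi^*(\Omega^k)$ is bounded by $C(n+1)^k$, so
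\begin{equation}\label{e_yomdin}
v_n:=\sup_z\int_{\mathbb B_n(z,20\eta)}\Omega^k\leq Ce^{2\epsilon'n}.
\end{equation}

\begin{lemma}\label{l_CLN}
For $1\leq M<\infty$, the mass of $\Theta_M^k$ on $\mathbb B_n(z,10\eta)$ is at most $C(nM)^kv_n$.
\end{lemma}
\proof
This is the Chern-Levine-Nirenberg argument. Fix radii $10\eta=r_k<\cdots<r_0=20\eta$, and let $1\leq p\leq k$. Choose functions $0\leq\zeta_j\leq1$, uniformly bounded in $\Cc^2$, equal to $1$ on the ball of center $f^j(z)$ and radius $r_p$, and supported in the concentric ball of radius $r_{p-1}$. By the Cauchy-Schwarz inequality, $\zeta:=\prod_{j=0}^n\zeta_j\circ f^j$ satisfies $\pm\ddc\zeta\leq Cn\Omega$. As $\Theta_0\leq\Omega$, an integration by parts gives
\begin{align*}
\int_{\mathbb B_n(z,r_p)}\Theta_M^p\wedge\Omega^{k-p}&\leq\int\big(\zeta\Theta_0+\max(u,-M)\ddc\zeta\big)\wedge\Theta_M^{p-1}\wedge\Omega^{k-p}\\
&\leq CnM\int_{\mathbb B_n(z,r_{p-1})}\Theta_M^{p-1}\wedge\Omega^{k-p+1}.
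\end{align*}
We apply this for $p=k,\ldots,1$.
\endproof

The next lemma is an area-diameter inequality in the spirit of Briend-Duval \cite{BD01}. Its proof applies Lelong's inequality to the graph of the iterates, as in Gromov \cite{Gromov03}. Define
$$e(z):=\int_{\mathbb B_n(z,3\eta)}\omega\wedge\Omega^{k-1}.$$

\begin{lemma}\label{l_diam}
Every connected set $K\subset\mathbb B_n(z,2\eta)$ satisfies $(\diam\,K)^2\leq Cv_n\,e(z)$.
\end{lemma}
\proof
Since $\eta$ is small, the ball of center $f^j(z)$ and radius $4\eta$ admits a holomorphic chart $\phi_j$ which is bi-Lipschitz with constant $2$. Let $h$ be a coordinate of $\phi_0$ and let $\lambda>0$. Consider the embedding
$$\Phi:=(\lambda h,\phi_0,\phi_1\circ f,\ldots,\phi_n\circ f^n)$$
of $\mathbb B_n(z,3\eta)$ in a Euclidean space. As $(dh\wedge d\overline h)^2=0$, the volume of its image is at most $C(v_n+\lambda^2e(z))$.

For $w\in K$, consider the Euclidean ball of center $\Phi(w)$ and radius $\eta/4$. Its preimage lies in $\mathbb B_n(w,\eta/2)\Subset\mathbb B_n(z,3\eta)$. So the image of $\Phi$ meets this ball in a closed analytic set of dimension $k$ through the center. By Lelong's inequality, the volume of this set is at least a positive constant which depends only on $k$ and $\eta$.

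Since $K$ is connected, it contains at least $\lambda\,\diam\,h(K)/\eta$ points at which the values of $\lambda h$ are at mutual distances at least $\eta/2$. The corresponding balls are disjoint. Hence
$$\lambda\,\diam\,h(K)\leq C(v_n+\lambda^2e(z)).$$
We take $\lambda^2=v_n/e(z)$ and let $h$ run over the coordinates of $\phi_0$.
\endproof

\noindent
{\bf End of the proof of Proposition \ref{p_truncate}.}
Assume that $\|\varphi\|_{\Cc^2}\leq1$, and put $O:=\{u<1-M\}$. As $f$ is Lipschitz, we can fix $C_1$ so large that
\begin{equation}\label{e_almost}
\dist(f^j(z),f^{n+j}(z))\leq\eta/4\qquad\text{for } z\in O\text{ and } 0\leq j\leq n.
\end{equation}
We have
$$\Theta_\infty^k-\Theta_M^k=\ddc\Big(\big(u-\max(u,-M)\big)\sum_{j=0}^{k-1}\Theta_\infty^j\wedge\Theta_M^{k-1-j}\Big).$$
The current inside $\ddc$ is supported by $\{u\leq-M\}$, which meets each connected component $K$ of $O$ in a compact set. So the measures $\Theta_\infty^k$ and $\Theta_M^k$ agree outside $O$, and every pluriharmonic function on $K$ has integral zero against their difference. In particular, they have the same mass on $K$. It follows that
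$$\Big|\int_K\varphi\,(\Theta_\infty^k-\Theta_M^k)\Big|\leq C(\diam\,K)^2\,\Theta_M^k(K).$$
Indeed, this is clear if $\diam\,K\geq\eta$. Otherwise, we subtract from $\varphi$ its Taylor polynomial of order $1$ in a chart centered at a point of $K$. If $K_z$ denotes the component of $O$ which contains $z$, we obtain
\begin{equation}\label{e_components}
|\langle\Theta_\infty^k-\Theta_M^k,\varphi\rangle|\leq C\int_O(\diam\,K_z)^2\,\Theta_M^k(dz).
\end{equation}

We claim that, for $z\in O$,
\begin{equation}\label{e_shift}
(\diam\,K_z)^2\leq Cv_n\sum_{j=0}^ne(f^j(z)).
\end{equation}
If $K_z\subset\mathbb B_n(z,\eta)$, this is given by Lemma \ref{l_diam}. Otherwise, take a path in $K_z$ which starts at $z$ and leaves $\mathbb B_n(z,\eta)$, and let $\gamma$ be its part up to the first exit. Then $\diam\,f^j(\gamma)\geq\eta$ for some $0\leq j\leq n$. By \eqref{e_almost}, we have $f^j(\gamma)\subset\mathbb B_n(f^j(z),2\eta)$. So Lemma \ref{l_diam} gives $\eta^2\leq Cv_ne(f^j(z))$. As $\diam\,K_z$ is bounded, the claim follows.

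Fix $j\leq n$ and a point $y$. By \eqref{e_almost} again, the set of $z\in O$ with $f^j(z)\in\mathbb B_n(y,3\eta)$ is contained in $\mathbb B_n(z',10\eta)$ for any of its points $z'$. Fubini's theorem and Lemma \ref{l_CLN} give
$$\int_Oe(f^j(z))\,\Theta_M^k(dz)\leq C(nM)^kv_n\int_{\P^k}\omega\wedge\Omega^{k-1}\leq Cn^{2k}v_n\,q^{(k-1)n}.$$
Combining this with \eqref{e_components} and \eqref{e_shift}, we get the bound $Cn^{2k+1}v_n^2q^{(k-1)n}$. We conclude with \eqref{e_yomdin}.
\hfill$\square$

\medskip\noindent
{\bf End of the proof of Theorem \ref{th_2}.}
Assume first that $\|\varphi\|_{\Cc^2}\leq1$, and let $M=C_1n$ be as above. Counted with multiplicity, $P_n$ has $1+q^n+\cdots+q^{kn}$ points \cite{DS10}. So the positive measures
$$\Theta_\infty^k-\sum_{a\in P_n}\delta_a\qquad\text{and}\qquad\Theta_0^k-q^{kn}\mu_n$$
have mass $O(q^{(k-1)n})$. An integration by parts gives
$$|\langle\Theta_M^k-\Theta_0^k,\varphi\rangle|=\Big|\int\max(u,-M)\,\ddc\varphi\wedge\sum_{j=0}^{k-1}\Theta_M^j\wedge\Theta_0^{k-1-j}\Big|\leq CMq^{(k-1)n}.$$
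Recall from \cite{DS10} that $\mu=T^k$, where the Green current $T=\omega+\ddc G$ has a bounded potential $G$ and satisfies $f^*(T)=qT$. Hence $T-q^{-n}(f^n)^*\omega=q^{-n}\ddc(G\circ f^n)$, and the same integration by parts gives $|\langle\mu_n-\mu,\varphi\rangle|\leq Cq^{-n}$.

These estimates and Proposition \ref{p_truncate} bound the left-hand side in Theorem \ref{th_2} by $Ce^{5\epsilon'n}q^{-n}$. As $\epsilon'$ is arbitrary, the case $\alpha=2$ follows. If $\alpha<2$ and $\|\varphi\|_{\Cc^\alpha}\leq1$, then $\varphi$ is uniformly within $Cs^\alpha$ of a function of $\Cc^2$ norm at most $Cs^{\alpha-2}$. The choice $s=q^{-n/2}$ gives the result.
\hfill$\square$

\begin{remark}\label{rk_optimal}\rm
The exponents in Theorems \ref{th_1} and \ref{th_2} cannot be improved in general. Let $f$ be a Latt\`es map of $\P^k$. Such maps exist in every dimension, and their equilibrium measures are absolutely continuous, see \cite{DS10}. Put $s:=cq^{-n/2}$. The $s$-neighbourhood of $P_n$ has volume $O(c^{2k})$. So, for $c$ small and all $n$, its $\mu$-measure is at most $1/2$. Choose a smooth function $0\leq\varphi\leq1$ which vanishes on $P_n$, equals $1$ outside this neighbourhood and satisfies $\|\varphi\|_{\Cc^\alpha}\leq Cs^{-\alpha}$. The left-hand sides in both theorems are then at least $1/2$, hence at least $C^{-1}\|\varphi\|_{\Cc^\alpha}q^{-\alpha n/2}$.

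For the estimate on $\#Q_n$, consider the map $z\mapsto2z$ on a complex torus of dimension $k$. Here $d_{k-1}/d_t=1/4$ and $d_t^{-n}\#P_n=(1-2^{-n})^{2k}$. So the error is exactly of order $(d_{k-1}/d_t)^{n/2}$. This example also shows that Theorem \ref{th_2} does not extend to all compact K\"ahler manifolds when $\alpha>1$.
\end{remark}

\end{document}
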